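# Kudla's modularity conjecture on toroidal compactifications of orthogonal Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the generating series of the Zariski closures of special cycles on a toroidal compactification of an orthogonal Shimura variety is a mock Siegel modular form. This holds in the Chow group and in every codimension. The completion is explicit: it is built from incomplete theta integrals over the hyperbolic polytopes of the fan, and from definite theta series at the one-dimensional cusps. We deduce Kudla's conjecture that the series becomes a holomorphic Siegel modular form after a correction by finitely many boundary cycles with rational coefficients.

## 1. Introduction

Let $L$ be an even lattice of signature $(n,2)$ with $n\ge1$, and let $D$ be a component of its period domain. Let $\Gamma\subset O(L)$ be a neat subgroup of finite index that preserves $D$ and acts trivially on $L^\vee/L$. Let $\bar X$ be any projective toroidal compactification of $X=\Gamma\backslash D$, with Hodge bundle $\omega$. Fix $1\le g\le n$, and put $d=g-1$ and $\mathrm{CH}^g=\mathrm{CH}_{n-g}(\bar X)$.

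For $x\in(L^\vee)^g$ put $Q(x)=\frac12((x_i,x_j))$, and let $\phi_x\in\mathbb C[(L^\vee/L)^g]$ be the basis vector of its class. Suppose that $x$ spans a positive definite space, of dimension $r(x)\ge0$. Let $\iota_x:\bar X_x\to\bar X$ be the compactification, for the induced fans, of the Shimura variety $\Gamma_x\backslash(D\cap x^\perp)$ [Ha]. Summing over such $x$, define
$$Z_T=\sum_{x\bmod\Gamma,\ Q(x)=T}(-\omega)^{g-r(x)}\cap\iota_{x*}[\bar X_x]\ \phi_x,\qquad Z(\tau)=\sum_TZ_T\,q^T .$$
Here $\tau$ lies in the Siegel upper half-space of genus $g$. We write $v=\operatorname{Im}\tau$, $\mathbf e(z)=e^{2\pi iz}$ and $q^T=\mathbf e(\operatorname{tr}T\tau)$.

### Previous results

On the open variety $X$, the series $Z$ is a Siegel modular form. This is due to Kudla–Millson [KM] in cohomology, and to Borcherds [Bo2], Zhang [Zh] and Bruinier–Raum [BR] in the Chow group. On $\bar X$ boundary terms are needed, as Hirzebruch and Zagier [HZ] found for Hilbert modular surfaces. Kudla asked for the extension to $\bar X$ in [Ku1, Problem 3]. Two cases were known.

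* For divisors, Bruinier–Zemel [BZ] found a modular correction. Engel–Greer–Tayou [EGT] proved mock modularity with an explicit completion; see also García [Ga].
* For zero-cycles, Bruinier–Rosu–Zemel [BRZ] proved modularity after projection to degree zero. They left open the mock modularity of the series of degrees.

For ball quotients, Greer–Tayou [GT1] proved an analogue in cohomology up to the middle codimension. Their 2026 survey states the orthogonal problem as [GT2, Conjecture 2.2] and records it as open. It also records the expectation that $Z$ is mock modular.

### New results

In §2 we define an explicit series $\Theta(\tau)=\sum_T\Theta_T(v)q^T$ whose coefficients are classes supported on $\bar X\smallsetminus X$.

**Theorem A.** *For every $1\le g\le n$, the series*
$$\widehat Z(\tau)=\sum_T\Big(Z_T+\int_1^\infty\Theta_T(tv)\,\frac{dt}t\Big)q^T$$
*has coefficients in a finite-dimensional subspace of $\mathrm{CH}^g_{\mathbb C}\otimes\mathbb C[(L^\vee/L)^g]$. It converges absolutely and locally uniformly. It transforms under $\mathrm{Mp}_{2g}(\mathbb Z)$ with weight $1+\frac n2$ and the Weil representation $\rho_{L,g}$. Each integral tends to $0$ as $v\to\infty$ along a ray.*

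**Theorem B** (Kudla's conjecture, in the form [GT2, Conjecture 2.2]). *There is a subspace $B\subset\mathrm{CH}^g_{\mathbb Q}$, spanned by finitely many cycles in $\bar X\smallsetminus X$, with the following property. There are elements $b_T\in B\otimes\mathbb Q[(L^\vee/L)^g]$ such that $\sum_{T\ge0}(Z_T+b_T)q^T$ is a holomorphic Siegel modular form of weight $1+\frac n2$ and type $\rho_{L,g}$. In particular, the components of the $Z_T$ span a finite-dimensional subspace of $\mathrm{CH}^g_{\mathbb Q}$.*

The completion in Theorem A is canonical. The correction in Theorem B is unique up to a $B$-valued holomorphic modular form. For $g=n$, taking degrees in Theorem A gives the mock modularity expected in [BRZ]; we do not identify that completion with an Eisenstein series.

### Method

Funke and Kudla [FK] complete indefinite theta series by integrating theta forms over geodesic cells. They use a primitive of the form $\int_1^\infty(\cdots)\,dt/t$ and Stokes' theorem. We apply this idea in higher genus to the cells of the fan. The rational equivalences among toric strata make these cells a cycle with coefficients in the Chow group, so Stokes' theorem applies. It reduces each Fourier–Jacobi coefficient to the case of divisors, as in Zhang's method [Zh].

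The cells are not compact, and mass escapes into their ideal vertices. We show that the escaping mass is exactly a Néron local height on the Kuga–Sato boundary divisor. Convergence then follows from an inhomogeneous version of Pollack's quantitative Sturm bound [Po].

## 2. The boundary and the series $\Theta$

We use the standard description of $\bar X$; see [AMRT], [BZ], [EGT].

**Zero-dimensional cusps.** Let $I=\mathbb Q\ell$ be an isotropic line, with $\ell\in L$ primitive. Put
$$K=(I^\perp/I)_{\mathbb R},\qquad\Lambda_I=(L^\vee\cap I^\perp)/(L\cap I).$$
Represent points of $D$ by vectors $\varpi$ with $(\varpi,\ell)=1$. Then $D$ is a tube domain over a component $\mathcal C$ of the negative cone of $K$. For $y\in\mathcal C$ put $|y|=\sqrt{-(y,y)}$.

The unipotent radical of $\Gamma_I$ acts by translation by a lattice $N_I\subset K$. For $x\in\Lambda_I$, the function $\mathbf e((\varpi,x))$ is a constant multiple of a character of the torus $K_{\mathbb C}/N_I$. Over this cusp, $\bar X$ is locally the toric variety of a fan $\Sigma_I$.

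Call a cone $\sigma\in\Sigma_I$ *interior* if it meets $\mathcal C$. Its orbit closure is then a complete toric variety, whose image in $\bar X$ has class $[V(\sigma)]$. By neatness, its stabilizer in $\Gamma_I/N_I$ is trivial. The bundle $\omega$ is trivial on $V(\sigma)$.

Put $S_\sigma=\{y\in\sigma:|y|=1\}$. This is a hyperbolic polytope, possibly with ideal vertices. Let $N_\sigma=N_I\cap\mathbb R\sigma$, and let $\operatorname{cov}(\sigma)$ be the square root of the absolute value of its Gram determinant. Unless otherwise indicated, $\sum_\sigma$ runs over the finitely many $\Gamma$-orbits of pairs $(I,\sigma)$ with $\sigma$ interior of dimension $g$.

**One-dimensional cusps.** For an isotropic plane $J$, put
$$M=(J^\perp/J)_{\mathbb R},\qquad\Lambda_J=(L^\vee\cap J^\perp)/(L\cap J).$$
The space $M$ is positive definite. Write $\bar x\in M$ for the image of $x\in\Lambda_J$.

For a line $I\subset J$, extend $\ell$ to a basis $\ell,e$ of $L\cap J$ such that the image of $e$ lies in $\overline{\mathcal C}$. Define $n_J>0$ by $N_I\cap\mathbb Re=\mathbb Zn_Je$. It does not depend on $I$.

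The ray through $e$ gives a boundary divisor $\Delta_J$. Its open part $\Delta_J^\circ$ is a torsor under an abelian scheme over a modular curve. Each $x\in\Lambda_J$ defines a morphism
$$\zeta_x=(\varpi,x)\bmod(\varpi,L\cap J)$$
from $\Delta_J^\circ$ to the universal elliptic curve. It is additive in $x$.

For $x\in\Lambda_J^d$, let $r$ be the rank of $\bar x$. The locus $\bigcap_i\zeta_{x_i}^{-1}(0)$ is empty or smooth of codimension $r$. Put
$$A(x)=(-\omega)^{d-r}\cap\Big[\,\overline{\textstyle\bigcap_i\zeta_{x_i}^{-1}(0)}\,\Big]\in\mathrm{CH}^g .$$

**Proposition 1.** *The classes $A(x)$ span a finite-dimensional space. The limit $\mathcal P_J(\bar x)=\lim_{N\to\infty}N^{-2d}A(Nx)$ exists in $\mathrm{CH}^g_{\mathbb R}$, and it is a quadratic form in $\bar x_1\wedge\dots\wedge\bar x_d$.*

This is proved in §5. For $g=1$ it says $\mathcal P_J=[\Delta_J]$.

**The series.** For $y\in S_\sigma$ and $x\in K^g$, let $\mathsf G_y(x)$ be the Gram matrix of the orthogonal projections of the $x_j$ to $T_yS_\sigma$. Regard $(x,y)$ as a row vector. Define the incomplete theta integral
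$$\vartheta_\sigma(\tau)=\frac{\operatorname{cov}(\sigma)}{2\sqrt{\det(8\pi^2v)}}\int_{S_\sigma}\sum_{x\in\Lambda_I^g}\sum_{r=0}^{d}(-1)^{d-r}(g-r)!\,\operatorname{tr}\!\big({\textstyle\bigwedge^r}(4\pi v\,\mathsf G_y(x))\big)\,e^{-2\pi(x,y)v(x,y)^t}q^{Q(x)}\phi_x\ d\mathrm{vol}(y).$$
The sum is taken before the integral. Convergence is proved in Lemma 6.

On $M^g$, let $\Delta$ be the Laplacian and put $\mathcal P_J^\sharp(x)=\sum_i\mathcal P_J(x_1,\dots,\widehat{x_i},\dots,x_g)$. By Proposition 1, $\mathcal P_J^\sharp$ is $O(g)$-invariant. For any real matrix $b$ with $bb^t=4\pi v$, put
$$\vartheta_J(\tau)=\frac{n_J}{\det(4\pi v)}\sum_{x\in\Lambda_J^g}\big(e^{-\Delta/2}\mathcal P_J^\sharp\big)(\bar xb)\,q^{Q(x)}\phi_x .$$
Finally,
$$\boxed{\ \Theta(\tau)=\sum_\sigma\vartheta_\sigma(\tau)\,[V(\sigma)]+\sum_{J\bmod\Gamma}\vartheta_J(\tau).\ }$$

**Coordinates at an ideal vertex.** Let $g\ge2$, and let $e$ span an isotropic ray of $\sigma$. Choose an isotropic $e'\in K$ with $(e,e')=-1$, and identify $M$ with $\langle e,e'\rangle^\perp$. Put $s(y)=-(y,e)$.

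On the slice $s=1$, write $y=e'+w+te$ with $w\in M$, and put $\eta=|y|^2=2t-(w,w)$. For large $\eta$, the slice of $\sigma$ is given by $w\in P$, where $P\subset M$ is a compact polytope of dimension $d-1$. It is the cross-section of the cone $\sigma/e$.

Let $w_1,\dots,w_{d-1}$ be an orthonormal frame of $P$. Define $\kappa>0$ so that $\kappa\,y\wedge w_1\wedge\dots\wedge w_{d-1}$ generates $\bigwedge^d(N_\sigma/\mathbb Zn_Je)$.

The majorant $\|x\|_y^2=(x,x)+2(x,y)^2/|y|^2$ of $x=m+\alpha e+\gamma e'$ is
$$\|x\|_y^2=\tfrac12\gamma^2\eta+(m-\gamma w,m-\gamma w)+2\eta^{-1}\big(\alpha-(m,w)+\tfrac12\gamma(w,w)\big)^2.\tag{1}$$

We write $G_\delta$ for the centred Gaussian density of variance, or covariance matrix, $\delta$. The letters $c_0$ and $C$ denote positive constants that may change from line to line.

## 3. Two facts about toric strata

**Balancing.** Let $n_\sigma$ generate $\bigwedge^gN_\sigma$, and orient $S_\sigma$ accordingly. Let $\sigma_0$ be an interior cone of dimension $g-1$. The divisors of the characters of $V(\sigma_0)$ give the relation
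$$\sum_{\sigma\supset\sigma_0}n_\sigma\otimes[V(\sigma)]=0,$$
where the orientations are chosen to induce the same orientation on $\sigma_0$. Equivalently,
$$\sum_{\sigma\in\Sigma_I,\ \dim\sigma=g}S_\sigma\otimes n_\sigma\otimes[V(\sigma)]\quad\text{is a locally finite cycle.}\tag{2}$$

**Displacement.** Consider any fan for a lattice $N$, and independent characters $x=(x_1,\dots,x_r)$. Let $\sigma$ have dimension $r+1$, and let $n_0,\dots,n_r$ be a basis of $N_\sigma$. Put
$$c_\sigma(x)=\pm\sum_j(-1)^j\det\big(x_i(n_k)\big)_{k\ne j}\,n_j,$$
with the sign chosen so that $c_\sigma(x)\in\sigma$ when this is possible. This vector is nonzero exactly when $x:\mathbb R\sigma\to\mathbb R^r$ is onto, and it then spans the kernel.

Let $W$ be a fibre of the map of tori defined by $x$. The normalized closures of its components are toric varieties for the fan induced on $\ker x$. For the primitive generator $c$ of a ray of that fan, let $D_c$ be the sum of the corresponding divisors over all components.

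**Lemma 2.** *Suppose that $c$ lies in the relative interior of $\sigma_0$ and that $V(\sigma_0)$ is complete. For generic $a\in\mathbb R^r$, the push-forward of $D_c$ to $V(\sigma_0)$ is rationally equivalent to*
$$\sum_{\sigma\supset\sigma_0,\ \dim\sigma=r+1,\ a\in x(\sigma)}m_\sigma[V(\sigma)],\qquad\text{where }m_\sigma c=c_\sigma(x).$$

*Proof.* If $\mathbb R\sigma_0\cap\ker x\ne\mathbb Rc$, then $D_c$ is contracted and the sum is empty.

Otherwise each component of $D_c$ maps finitely onto the closure of a translated subtorus of $V(\sigma_0)$. The fan displacement rule [FS] expresses the closure of a subtorus with lattice $N'$ as $\sum[N:N'+N_\sigma][V(\sigma)]$. The sum is over the cones of complementary dimension that meet a generic translate of $N'_{\mathbb R}$.

Apply this rule in $N/N_{\sigma_0}$ and include the degree of the finite map. Each component gives the cones in the statement, with multiplicity $[x(N):x(N_\sigma)]$. There are $[\mathbb Z^r:x(N)]$ components. So the total multiplicity is $[\mathbb Z^r:x(N_\sigma)]$, which is the greatest common divisor of the minors defining $c_\sigma(x)$. ∎

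## 4. Divisors

For $x\in K$ and $y\in\mathcal C$, put $u=(x,y)$ and
$$\psi_{x,\delta}(y)=\frac12\int_{\mathbb R}\big|u+|y|t\big|\,G_\delta(t)\,dt,\qquad\nu_{x,\delta}(y)=\partial_\delta\psi_{x,\delta}(y)=\tfrac12|y|\,G_\delta(u/|y|).$$
Both functions are homogeneous of degree one in $y$. For $g=1$, put $\varepsilon=1/(4\pi v)$ and let $c$ run over the primitive generators of interior rays, modulo $\Gamma$. Our definitions give
$$\widehat Z=Z+\sum_c\sum_{x\in\Lambda_I}\big(\psi_{x,\varepsilon}(c)-\tfrac12|(x,c)|\big)q^{Q(x)}\phi_x[V(c)]+\varepsilon\sum_Jn_J\sum_{x\in\Lambda_J}q^{Q(x)}\phi_x[\Delta_J].\tag{3}$$
This is the completion of [EGT]. We need it in the Chow group for all $n\ge1$, so we derive it from Borcherds products by the duality argument of [Bo2] and [ES].

**Proposition 3.** *For $g=1$ and every linear functional $\beta$ on $\mathrm{CH}^1_{\mathbb R}$, the series $\beta\widehat Z$ converges and is modular of weight $k=1+n/2$.*

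*Proof.* Let $f=\sum f_mq^m$ be weakly holomorphic of weight $2-k$ for the dual representation, with sufficiently divisible integral coefficients. Such forms span the space of all weakly holomorphic forms.

We use the Borcherds product $\Psi(f)$; see [Bo1, Theorems 10.3, 10.4, 13.3], and also [Bo2], [HM], [Ku2]. Its square is a rational section of $\omega^{\langle f_0,\phi_0\rangle}$, with divisor $\sum_{m>0}\langle f_{-m},Z_m\rangle$ on $X$. The orders of $\Psi(f)$ along $V(c)$ and $\Delta_J$ are given by the Weyl vector. They are, respectively,
$$\frac{|c|}{8\sqrt2\,\pi}\int^{\rm reg}\Big\langle f,\sqrt v\sum_{x\in\Lambda_I}e^{-2\pi v(x,c)^2/|c|^2}q^{Q(x)}\phi_x\Big\rangle d\mu,\qquad\frac{n_J}{8\pi}\int^{\rm reg}\Big\langle f,\sum_{x\in\Lambda_J}q^{Q(x)}\phi_x\Big\rangle d\mu .$$
The integrals are over $\mathrm{SL}_2(\mathbb Z)\backslash\mathfrak H$ with the hyperbolic measure. Hence
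$$\sum_{m\ge0}\langle f_{-m},Z_m\rangle=-\int^{\rm reg}\langle f,v\Theta\rangle\,d\mu\quad\text{in }\mathrm{CH}^1_{\mathbb R}.\tag{4}$$

Put $F^-=\beta(\widehat Z-Z)$. Then $-2iv^2\partial_{\bar\tau}F^-=-v\beta\Theta$, which is modular of weight $k-2$. Solve a $\bar\partial$-equation on the compactified modular curve, allowing a pole at the cusp. This gives a smooth modular $F$ of weight $k$ such that $F-F^-=\sum_{m\gg-\infty}a_mq^m$ is holomorphic.

Stokes' theorem gives $\sum\langle f_{-m},a_m\rangle=-\int^{\rm reg}\langle f,v\beta\Theta\rangle d\mu$. By (4), the formal series $\beta Z-\sum a_mq^m$ is orthogonal to every $f$. By Serre duality it is a weakly holomorphic modular form. Adding $F$ proves the claim. ∎

From now on we assume $g\ge2$, except in §8.

## 5. Canonical classes at the one-dimensional cusps

We begin with an estimate. For a set $R$ of indices, write $du_R=\bigwedge_{j\in R}du_j$.

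**Lemma 4.** *Fix a compact polytope $P$ and a lattice $\Lambda\subset\mathbb R^k$. Let $u:P\to\mathbb R^k$ be affine, with linear part of norm at most $U$. Then, for all $t_1,\dots,t_k>0$,*
$$\int_P|du_R|\sum_{a\in\Lambda}\prod_jG_{t_j}(u_j+a_j)\,dw\ll(1+U)^k\prod_{j\notin R}\big(1+t_j^{-1/2}\big).$$

*Proof.* Cut $\mathbb R^k$ into unit cubes $\prod_jE_j$. Each cube meets $O((1+U)^k)$ of the translates $u(P)+a$. By the coarea formula, the part of one translate in one cube contributes
$$O\Big(\prod_{j\in R}\int_{E_j}G_{t_j}\ \prod_{j\notin R}\sup_{E_j}G_{t_j}\Big).$$
Now sum over the cubes. ∎

Fix $J$ and $x\in\Lambda_J^d$. In this section, $\sum_{(\sigma,e)}$ runs over the $\Gamma_J$-orbits of triples $(I,\sigma,e)$, where $\sigma\in\Sigma_I$ has dimension $g$ and contains $e$, and $I+\mathbb Qe=J$. For each triple, a lift of $x$ to $\Lambda_I^d$ defines an affine map $u(w)=(x,y)$ from $P$ to $\mathbb R^d$. It is well defined modulo $\mathbb Z^d$.

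Write $\det(du\,|\,\xi)$ for the determinant of the $d\times(d-1)$ matrix $du$ with a column $\xi$ adjoined. Let $G^{\rm per}$ denote periodization over $\mathbb Z^d$, and let $\partial$ be the column of partial derivatives on $\mathbb R^d$. For a positive definite matrix $\epsilon$ and $a\in\mathbb R^d/\mathbb Z^d$, define the *local height*
$$H(x;a)=\frac14\sum_{(\sigma,e)}\kappa\,[V(\sigma)]\int_0^\infty t\int_P\big(\det(du\,|\,\epsilon\partial)^2G^{\rm per}_{t\epsilon}\big)(u(w)+a)\,dw\,dt.\tag{5}$$
Put $H(x)=H(x;0)$.

Second derivatives of $G_{t\epsilon}$ are $O(t^{-1}G_{2t\epsilon})$. By Lemma 4, the integrand of the $t$-integral is therefore $O(t^{-1/2})$ near $0$. By Poisson summation it decays exponentially at infinity. These bounds are uniform in $a$ and polynomial in $\bar x$. So $H(x;a)$ is continuous in $a$ and polynomially bounded in $\bar x$.

The next statement contains Proposition 1.

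**Proposition 5.** *The function $H$ does not depend on $\epsilon$. We have*
$$A(x)=\mathcal P_J(\bar x)+H(x),\tag{6}$$
*where $\mathcal P_J$ is a quadratic form in $\bar x_1\wedge\dots\wedge\bar x_d$. Moreover, $N^{-2d}H(Nx)\to0$.*

*Proof.* **Step 1: Fourier coefficients.** For $0\ne k\in\mathbb Z^d$, define a symmetric bilinear form by
$$m_k(\xi,\xi')=\sum_{(\sigma,e)}\kappa[V(\sigma)]\int_P\det(du\,|\,\xi)\det(du\,|\,\xi')\,\mathbf e(k\cdot u)\,dw .$$
Intersect the cycle (2) with a high horosphere at $e$. Pair its coefficients, taken modulo $e$, with $s\wedge\iota_{\xi'}(x_1\wedge\dots\wedge x_d)$. This shows that $\sum\kappa\det(du\,|\,\xi')\,P\otimes[V(\sigma)]$ is a cycle on the compact quotients of the horospheres.

If $k\cdot\xi=0$, the form $\mathbf e(k\cdot u)\,\iota_\xi(du_1\wedge\dots\wedge du_d)$ on $\mathbb R^d/\mathbb Z^d$ is closed. It is a nonzero Fourier mode, so it is exact. Therefore $m_k(\xi,\xi')=0$. It follows that
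$$m_k(\xi,\xi)=\gamma_k\,(k\cdot\xi)^2$$
for some class $\gamma_k$. For $d=1$ this is automatic.

By (5), the function $H(x;\cdot)$ has mean zero. Its $k$-th Fourier coefficient is
$$-\frac{m_k(\epsilon k,\epsilon k)}{4\pi^2(k^t\epsilon k)^2}=-\frac{\gamma_k}{4\pi^2}.$$
So $H$ is independent of $\epsilon$. By a change of variables in (5), $H(x)$ is then invariant under $\mathrm{GL}_d(\mathbb Z)$.

We also have $\gamma_k(Nx)=N^{2d}\gamma_{Nk}(x)$. Hence $N^{-2d}H(Nx)$ is the average of $H(x;\cdot)$ over the $N$-torsion points. This average tends to $0$.

**Step 2: dependence of $H$ on $x_d$.** Write $x=(x'',x_d)$, and split $u$ and $a$ in the same way. Let $H^0$ be the average of $H$ over $a_d$.

If $k_d=0$, then $\gamma_k=m_k(k,k)/|k|^4$ is a quadratic form in $\bar x_d$. Indeed, $\det(du\,|\,k)$ is linear in $du_d$, and the phase does not involve $u_d$. So $H^0$ is quadratic in $\bar x_d$.

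If $k_d\neq0$, compute $\gamma_k$ with $\xi=(0,\dots,0,1)^t$. The periodic Bernoulli function is $B_2(t)=\sum_{j\ne0}\mathbf e(jt)/(2\pi^2j^2)$. Comparing Fourier coefficients gives, for almost every $a$,
$$H-H^0=-\sum_{(\sigma,e)}[V(\sigma)]\,\kappa\,|\det du''|\sum_{w\in P,\ u''(w)+a''\in\mathbb Z^{d-1}}\tfrac12B_2(u_d(w)+a_d).$$
The right side vanishes if $\bar x''$ is dependent.

Suppose that $\bar x''$ is independent, and let $a\to0$ along a generic ray. At a zero $y$ of a lift of $u''$ we have $c_{\sigma/e}(x'')=\kappa|\det du''|\,y$. In the toric chart of $\Delta_J$, the locus $W=\bigcap_{i<d}\zeta_{x_i}^{-1}(0)$ is the union, over the lifts of $x''$, of the loci $\mathbf e((\varpi,x_i))=1$ for $i<d$. Lemma 2 and the continuity of $H$ now give
$$H(x)=H^0(x;0)-\sum_c\tfrac12s(c)\,B_2\Big(\frac{(x_d,c)}{s(c)}\Big)[D_c].\tag{7}$$
Here $D_c$ runs over the boundary divisors of the normalized closure of $W$, pushed forward to $\bar X$.

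**Step 3: dependence of $A$ on $x_d$.** On the universal elliptic curve, let $\mathcal J$ be the bundle of Jacobi forms of weight $0$ and index $12$. It is rigidified along the zero section and has an invariant metric. It has the section $\mathsf s=(\vartheta_{\rm Jac}/\eta_{\rm Ded})^{24}$, whose divisor is $24$ times the zero section.

Let $W_0$ be a component of $W$, where $\bar x''$ is now arbitrary. Suppose first that $\zeta_{x_d}$ is not identically zero on $W_0$. By the product formula for $\vartheta_{\rm Jac}$, the function $\|\zeta_{x_d}^*\mathsf s\|^{1/24}$ vanishes along $D_c$ to order $\frac12s(c)B_2((x_d,c)/s(c))$. So the extension of $\frac1{24}\zeta_{x_d}^*\mathcal J$ determined by the metric has Weil divisor class
$$\big[\,\overline{\zeta_{x_d}^{-1}(0)}\,\big]+\sum_c\tfrac12s(c)\,B_2\Big(\frac{(x_d,c)}{s(c)}\Big)D_c\tag{8}$$
on the normalized closure of $W_0$.

If $\zeta_{x_d}\equiv0$ on $W_0$, the extension is trivial. Formula (8) then holds with its first term replaced by $-\omega$. Indeed $B_2(0)=\frac16$, and the discriminant modular form gives $\omega=\sum_c\frac1{12}s(c)D_c$.

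The theorem of the cube gives an isometry
$$\zeta_{x_d+x_d'}^*\mathcal J\otimes\zeta_{x_d-x_d'}^*\mathcal J\cong\zeta_{x_d}^*\mathcal J^2\otimes\zeta_{x_d'}^*\mathcal J^2 .$$
So (8) satisfies the parallelogram law, and it is a quadratic form in $\bar x_d$.

Push (8) forward to $\bar X$, sum over $W_0$, and multiply by $(-\omega)^{d-1-\operatorname{rank}\bar x''}$. The first term becomes $A(x)$. Here we use that, when $\bar x_d$ lies in the span of $\bar x''$, the section $\zeta_{x_d}|_{W_0}$ is torsion, so it vanishes everywhere or nowhere. The second term is killed by $\omega$ if $\bar x''$ is dependent. Otherwise it is the sum in (7).

In every case $A(x)-H(x)$ is quadratic in $\bar x_d$. It is also $\mathrm{GL}_d(\mathbb Z)$-invariant, so it is quadratic in each variable, and hence polynomial. By Zariski density it is $\mathrm{SL}_d(\mathbb R)$-invariant. By the first fundamental theorem of invariant theory, it is a quadratic form in the Plücker coordinates. ∎

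## 6. The theta integrals

Fix a linear functional $\beta$ on $\mathrm{CH}^g_{\mathbb R}$, and put $\beta_\sigma=\beta[V(\sigma)]$.

### 6.1 Mixed Monge–Ampère measures

Let $f_0,\dots,f_d$ be smooth functions on $\mathcal C$, homogeneous of degree one. Their gradients $f_j':\mathcal C\to K^*$ descend to $\mathcal C/\mathbb R_{>0}$. Define a signed measure on the oriented polytope $S_\sigma$ by the $d$-form
$$[f_0;f_1,\dots,f_d]=\langle f_0'\wedge df_1'\wedge\dots\wedge df_d',\,n_\sigma\rangle .$$
The product is taken both in differential forms and in $\bigwedge K^*$. This is the mixed area measure of convex geometry.

Let $\mathsf D$ be the mixed discriminant, normalized by $\mathsf D(\alpha_1^2,\dots,\alpha_d^2)=\det(\alpha_1,\dots,\alpha_d)^2$. By Euler's identity, the measure equals $f_0\,\mathsf D(\operatorname{Hess}f_1,\dots,\operatorname{Hess}f_d)$ multiplied by

* $\operatorname{cov}(\sigma)\,d\mathrm{vol}$ on the hyperboloid, with $\mathsf D$ computed in an orthonormal frame;
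* $2n_J\kappa\,d\eta\,dw$ on the slice $s=1$, with $\mathsf D$ computed in the coframe $(d\eta,dw)$.

Direct differentiation gives, on the hyperboloid,
$$\nu_{x,\delta}=\tfrac12G_\delta(u),\qquad\operatorname{Hess}\psi_{x,\delta}=G_\delta(u)\big(du^2-\delta\,(dy,dy)\big).\tag{9}$$
On the slice it gives
$$\nu_{x,\delta}=\tfrac\eta2G_{\delta\eta}(u),\qquad\operatorname{Hess}\psi_{x,\delta}=\Big(\big(du+\tfrac\delta2d\eta\,\partial_u\big)^2-\delta\,(dw,dw)\Big)G_{\delta\eta}(u).\tag{10}$$

Write $\tau=\begin{pmatrix}\tau'&z\\z^t&\tau_g\end{pmatrix}$ and $x=(x',x_g)$. Put
$$v_g=\operatorname{Im}\tau_g,\qquad\lambda=\operatorname{Im}z/v_g,\qquad Y=\operatorname{Im}\tau'-v_g\lambda\lambda^t,\qquad b'=(4\pi Y)^{1/2},\qquad b_g=(4\pi v_g)^{1/2}.$$
Define the matrix $b$ by
$$\tilde x=xb=\big(x'b',\ b_g(x_g+x'\lambda)\big).$$
Then $bb^t=4\pi v$. For $\delta\in\mathbb R_{>0}^g$, put
$$\mu_i(x,\delta)=\frac{[\nu_{\tilde x_i,\delta_i};(\psi_{\tilde x_j,\delta_j})_{j\ne i}]}{\det b},\qquad\mu_{i,T}=\sum_{x\in\Lambda_I^g,\ Q(x)=T}\mu_i(x,\delta)\phi_x,\qquad W_{i,T}(\delta)=\sum_\sigma\beta_\sigma\int_{S_\sigma}\mu_{i,T}.$$

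Let $u_j=(\tilde x_j,y)$ and $\delta_S=\prod_{j\in S}\delta_j$. Below, $(R,S)$ runs over the partitions of $\{1,\dots,g\}\smallsetminus\{i\}$ into two sets. By (9),
$$\mu_i(x,\delta)=\frac{\operatorname{cov}(\sigma)}{2\det b}\prod_{j=1}^gG_{\delta_j}(u_j)\sum_{R,S}(-1)^{|S|}|S|!\,\delta_S\,|du_R|^2\,d\mathrm{vol}.\tag{11}$$
At $\delta=(1,\dots,1)$, the sum of (11) over $i$ is the kernel of $\vartheta_\sigma$. Rescaling gives
$$\sum_\sigma\beta_\sigma\int_1^\infty\vartheta_{\sigma,T}(tv)\frac{dt}t=\int_0^1\sum_iW_{i,T}(\theta,\dots,\theta)\,d\theta.\tag{12}$$

Near an ideal vertex $e$, group the tuples $x\perp e$ into classes $x+\mathbb Z^ge$. These classes form $\Lambda_J^g$. By (10), the sum of $\mu_i$ over one class is
$$\frac{n_J\kappa\,\eta}{\det b}\sum_{R\ne\emptyset,\,S}(-1)^{|S|}|S|!\,\delta_S\sum_E\det\big(du_{R,E}\,\big|\,(\tfrac12\delta_j\partial_j)_{j\in R}\big)^2\,\mathcal G_\delta(u)\ d\eta\,dw.\tag{13}$$
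Here $E$ runs over the sets of $|R|-1$ orthonormal coordinates on $P$, the matrix $du_{R,E}$ is the corresponding submatrix of $du$, and
$$\mathcal G_\delta(u)=\sum_{a\in\mathbb Z^g}\prod_jG_{\delta_j\eta}\big(u_j+(ab)_j\big).$$

### 6.2 A uniform bound

**Lemma 6.** *Let $\delta=(\theta,\dots,\theta,\theta')$ with $0<\theta\le\theta'\le1$. Then*
$$\int_{S_\sigma}|\mu_{i,T}|\le C_T\,\delta_i^{-1/2},\qquad\text{where }\sum_TC_T\,e^{-2\pi\operatorname{tr}Tv}<\infty .$$
*The $C_T$ do not depend on $\delta$, and the sum converges locally uniformly in $v$.*

*Proof.* **Termwise bound.** For $\delta_j\le1$ we have, on the hyperboloid,
$$e^{-(\tilde x_j,\tilde x_j)/4}\,G_{\delta_j}(u_j)\le2e^{-\|\tilde x_j\|_y^2/8}\,G_{4\delta_j}(u_j).$$
Also $2\pi\operatorname{tr}Q(x)v=\frac14\sum_j(\tilde x_j,\tilde x_j)$ and $|du_j|\le\|\tilde x_j\|_y$. So (11) gives
$$e^{-2\pi\operatorname{tr}Q(x)v}\,|\mu_i(x,\delta)|\ll\delta_i^{-1/2}e^{-c_0\|x\|_y^2}\sum_R|du_R|\prod_{j\in R}G_{4\delta_j}(u_j)\,d\mathrm{vol}.$$

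The fibres of $u_R$ are affine sections of a quadric. Inside a unit ball their regular parts have uniformly bounded volume. By the coarea formula, the integral of the right side over the unit ball about $y$ is $O(\delta_i^{-1/2}e^{-c_0\|x\|_y^2})$.

This handles every compact part of $S_\sigma$. Near an ideal vertex $e$, it also handles all $x\not\perp e$. Indeed, each range $2^k\le\eta\le2^{k+1}$ is covered by $O(1)$ unit balls, and (1) gives $\sum_{x\not\perp e}e^{-c_0\|x\|_y^2}\ll e^{-c_0'\eta}$ for some $c_0'>0$.

**The terms $x\perp e$.** We claim that
$$|\partial_j\partial_l\mathcal G_\delta|\ll\eta^{-1}(\delta_j\delta_l)^{-1/2}\,e^{-c_0\eta\max(\delta_j,\delta_l)}\,\mathcal G_{2\delta}.\tag{14}$$
Without the exponential factor this holds term by term. That suffices when $\eta\max(\delta_j,\delta_l)\le1$. Otherwise there are two cases.

* If $j$ or $l$ equals $g$, apply Poisson summation in $a_g$, which occurs only in the last factor.
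* If $j,l<g$, all the variances are at least $1$. Apply Poisson summation in all of $a$.

In both cases the derivative kills the constant Fourier mode, while the corresponding periodized Gaussian in $\mathcal G_{2\delta}$ is bounded below. This proves (14).

By (14) and the inequality $2|pp'|\le p^2+p'^2$, the density (13) is
$$\ll\sum_{R,S}\sum_{j\in R}\delta_S\,\delta_j\,e^{-c_0\eta\delta_j}\,|du_{R\smallsetminus j}|^2\,\mathcal G_{2\delta}.$$
Integrate over $P$ using Lemma 4. For $\eta\ge1$ the result is at most a polynomial in $\|\bar x\|$ times
$$\delta_i^{-1/2}\sum_{R,S}\sum_{j\in R}\delta_S^{1/2}\,\delta_j\,e^{-c_0\eta\delta_j}\big(1+(\delta_j\eta)^{-1/2}\big).\tag{15}$$
The $\eta$-integral of each term is $O(\delta_i^{-1/2}\delta_S^{1/2})$. Since $M$ is positive definite, the sum over $\Lambda_J^g$ with weights $e^{-2\pi\operatorname{tr}Q(x)v}$ converges. ∎

Thus the integrals $\vartheta_\sigma$ converge, and so does their contribution to $\widehat Z$. When $v$ is replaced by $tv$, the integral (12) is restricted to $\theta\le1/t$. It is therefore $O(t^{-1/2})$.

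### 6.3 Stokes' theorem

**Lemma 7.** *For each $T$, the form $\sum_iW_{i,T}\,d\delta_i$ is closed.*

*Proof.* Abbreviate $\nu_j=\nu_{\tilde x_j,\delta_j}$ and $\psi_j=\psi_{\tilde x_j,\delta_j}$. Up to a constant factor, $\partial_{\delta_j}\mu_{i,T}-\partial_{\delta_i}\mu_{j,T}$ equals $\langle d\Xi,n_\sigma\rangle$, where
$$\Xi=\sum_{Q(x)=T}\nu_i'\wedge\nu_j'\wedge\bigwedge_{l\ne i,j}d\psi_l'\ \phi_x .$$
The form $\Xi$ is $\Gamma_I$-invariant. Truncate along horospheres $\eta=\eta_1$ and apply Stokes' theorem. By (2), only the horospheres contribute.

For $\delta$ in a compact set, the terms with $x\not\perp e$ decay exponentially in $\eta$. So do the nonzero Poisson modes of the sums over $x+\mathbb Z^ge$.

The zero mode is an integral over $x+\mathbb R^ge$, so it factors over the columns $\tilde x_l$. Now
$$\int_{\mathbb R}\nu_{\tilde x_l+\alpha e,\delta_l}(y)\,d\alpha=\frac{|y|^2}{2s(y)}$$
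does not depend on $l$. The zero mode of $\Xi$ thus contains the wedge of a covector with itself, and it vanishes. So the boundary terms tend to $0$ as $\eta_1\to\infty$.

The zero mode of (13) also vanishes. The resulting exponential decay justifies differentiating $W_{i,T}$ under the integral. ∎

### 6.4 The limit $\theta\to0$

For $x'\in\Lambda_I^d$ with $c_\sigma(x')\in\sigma\cap\mathcal C$, let $p_\sigma(x')$ be the $G_{(4\pi Y)^{-1}}$-measure of the cone $x'(\sigma)\subset\mathbb R^d$. For all other $x'$, put $p_\sigma(x')=0$.

**Lemma 8.** *Suppose that $Q(x')=T'$ and $p_\sigma(x')\ne0$. Then $T'>0$. The majorant at $c_\sigma(x')$ is comparable to a fixed norm, within a factor polynomial in $1+\operatorname{tr}T'$. The sizes of $x'$ and $c_\sigma(x')$ are bounded by such a polynomial.*

*Proof.* Put $y=c_\sigma(x')$. The $x_i$ are independent and orthogonal to $y$. So $T'>0$ and $\|x_i\|_y^2=2T'_{ii}$.

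Suppose that $y$ is near an ideal vertex $e$. The kernel of $x'$ on $\mathbb R\sigma$ is the line $\mathbb Ry$, so some $(x_i,e)$ is nonzero. Then (1) gives $\eta\ll\operatorname{tr}T'$. The assertions now follow from (1). ∎

**Lemma 9.** *For fixed $\theta'$, the limit of $W_{g,T}(\theta,\dots,\theta,\theta')$ as $\theta\to0$ is*
$$\sum_\sigma\beta_\sigma\sum_{\substack{x\in\Lambda_I^g\\Q(x)=T}}p_\sigma(x')\,b_g^{-1}\nu_{b_gx_g,\theta'}\big(c_\sigma(x')\big)\,\phi_x+b_g^{-2}\sum_Jn_J\sum_{\substack{x\in\Lambda_J^g\\Q(x)=T}}\beta H(x')\,\phi_x .$$

*Proof.* Truncate $S_\sigma$ at a height $\eta_1$ above the finitely many points given by Lemma 8.

**The compact part.** By the termwise bound in Lemma 6, we may take the limit term by term. In (11), the coarea formula shows that the terms with $S\ne\emptyset$ are $O(\theta^{|S|/2})$. The remaining term is
$$\frac{\operatorname{cov}(\sigma)}{\det b}\,\nu_{\tilde x_g,\theta'}\prod_{j\le d}G_\theta(u_j)\,|du_1\wedge\dots\wedge du_d|^2\,d\mathrm{vol}.$$
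It vanishes unless $x'$ maps $\mathbb R\sigma$ onto $\mathbb R^d$. In that case it concentrates at the common zero $y_0$ of $u_1,\dots,u_d$, if there is one.

Near $y_0$, these functions identify $S_\sigma$ with the cone $(x'b')(\sigma)$. By Cramer's rule,
$$\operatorname{cov}(\sigma)\,|du_1\wedge\dots\wedge du_d|(y_0)\,y_0=\det b'\cdot c_\sigma(x').$$
Also $(\tilde x_g,y_0)=b_g(x_g,y_0)$. This gives the first sum.

**The part $\eta>\eta_1$.** The terms $x\not\perp e$ contribute $O(e^{-c_0\eta_1})$, uniformly in $\theta$.

In (13) with $i=g$, sum first over $a_g$. The last Gaussian becomes $b_g^{-1}+O(e^{-c_0\eta})$, with constants depending on $\theta'$. Bound the derivatives of the other Gaussians term by term and apply Lemma 4. The error again contributes $O(e^{-c_0\eta_1})$, uniformly in $\theta$.

For the constant $b_g^{-1}$, the terms with $S\ne\emptyset$ are $O(\theta^{1/2})$, as in (15). In the term $S=\emptyset$, return to the coordinates $u'=(x',y)$ and put $\epsilon=(4\pi Y)^{-1}$. This term becomes
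$$\frac{n_J\kappa}{4b_g^2}\int_{\eta_1}^\infty\theta^2\eta\int_P\big(\det(du'\,|\,\epsilon\partial)^2G^{\rm per}_{\theta\eta\epsilon}\big)(u'(w))\,dw\,d\eta .$$
Substitute $t=\theta\eta$ and let $\theta\to0$. By (5), the sum over all $(\sigma,e)$ tends to the second sum in the statement. Finally let $\eta_1\to\infty$. ∎

## 7. The Fourier–Jacobi expansion

Embed $\mathrm{Mp}_2(\mathbb Z)$ in $\mathrm{Mp}_{2g}(\mathbb Z)$ through the variable $\tau_g$. Its action fixes $Y$. Call a function *Jacobi invariant* if it satisfies the transformation law of Theorem A for this subgroup.

We use the transformation law of theta functions with characteristics [Bo1, Theorem 4.1]. Put $\varepsilon=1/(4\pi v_g)$. For fixed $x'$, the law shows that the series
$$\sum_{x_g\in\Lambda_I}\operatorname{Hess}\psi_{x_g+x'\lambda,\,\varepsilon}(y)\,q^{Q(x)}\phi_x\qquad\text{and}\qquad\sum_{x_g\in\Lambda_J}\big(e^{-\varepsilon\Delta/2}p\big)(\bar x_g+\bar x'\lambda)\,q^{Q(x)}\phi_x\tag{16}$$
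are Jacobi invariant. Here $p$ is any quadratic form on $M$. By (9), the first series is a Siegel theta function of signature $(n-1,1)$ with a polynomial of degree $(2,0)$. Both series have weight $\frac{n-2}2+2$.

Let $x'\in(L^\vee)^d$ span a positive definite space $U$, and put $L'=L\cap U^\perp$. The variety $\bar X_{x'}$ has dimension at least one. Let $\widehat Z_{x'}(\tau_g)$ be its completed series of divisors (3), composed with the functional
$$\beta\big((-\omega)^{d-r(x')}\cap\iota_{x'*}(\cdot)\big).$$
Write $x_g=x_g^U+x_g^\perp$, and define the formal Fourier series
$$F_1=\sum_{x'\bmod\Gamma}\ \sum_{x_g\in L^\vee/L'}q^{Q(x',\,x_g^U)}\,\widehat Z_{x'}(\tau_g)_{x_g^\perp}\ \phi_{(x',x_g)}.\tag{17}$$
The subscript denotes the component indexed by the class of $x_g^\perp$ in $L'^\vee/L'$.

The inner sum comes from the tensor product of $\widehat Z_{x'}$ with the Jacobi theta series of $L\cap U$. It is the image of that product under the usual intertwining map for $(L\cap U)\oplus L'\subset L$. By Proposition 3 it is Jacobi invariant. Only finitely many orbits $x'$ have a given Gram matrix.

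**Proposition 10.** *We have $\beta\widehat Z=F_1+F_2$ as formal Fourier series. Here $F_2$ converges absolutely and locally uniformly, and it is Jacobi invariant.*

*Proof.* **The polytope terms.** In (12), use Lemma 7 to replace the diagonal path from $(\alpha,\dots,\alpha)$ to $(1,\dots,1)$ by the broken path through $(\alpha,\dots,\alpha,1)$. Let $\alpha\to0$. By Lemma 6 and dominated convergence, (12) equals
$$\int_0^1\lim_{\theta\to0}W_{g,T}(\theta,\dots,\theta,\theta')\,d\theta'+\int_0^1\sum_{i\le d}W_{i,T}(\theta,\dots,\theta,1)\,d\theta.\tag{18}$$

Multiply the second integral by $q^T$ and sum over $T$. By Lemma 6, we may sum inside the integrals. For $i\le d$ and $\delta_g=1$, the measure $\mu_i$ is linear in
$$b_g^{-1}\operatorname{Hess}\psi_{\tilde x_g,1}=\operatorname{Hess}\psi_{x_g+x'\lambda,\varepsilon}.$$
Its coefficients depend only on $x'$, $Y$, $\theta$ and $y$. By (16), the resulting series is Jacobi invariant. We put it in $F_2$.

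**The terms $\vartheta_J$.** Let $\mathcal P^{(k)}$ be the polynomial in $d-k$ vectors obtained by applying $-\frac12\Delta$ to each of $k$ arguments of $\mathcal P_J$. In $\int_1^\infty\vartheta_{J,T}(tv)\,dt/t$, the tuple $x$ contributes
$$\frac{n_J}{(\det b)^2}\int_0^1\big(e^{-\theta\Delta/2}\mathcal P_J^\sharp\big)(\tilde x)\,d\theta=\frac{n_J}{(\det b)^2}\sum_{R\subsetneq\{1,\dots,g\}}\mathcal P^{(d-|R|)}(\tilde x_R).$$
The set $R=\{1,\dots,d\}$ gives $n_J\varepsilon\,\mathcal P_J(\bar x')$. The other sets fall into pairs $R$ and $R\cup\{g\}$, with $R\subsetneq\{1,\dots,d\}$. Each pair gives a kernel of the second type in (16), where $p$ depends only on $x'$ and $Y$. We put these terms in $F_2$ as well.

**What remains.** Evaluate the first integral in (18) by Lemma 9. By (6), the escaping mass $H$ and the polynomial $\mathcal P_J$ add up to the algebraic class $A$. So
$$\begin{aligned}\beta\widehat Z-F_2=\beta Z&+\sum_\sigma\beta_\sigma\sum_{x\in\Lambda_I^g}p_\sigma(x')\Big(\psi_{x_g,\varepsilon}-\tfrac12|(x_g,\cdot)|\Big)\big(c_\sigma(x')\big)\,q^{Q(x)}\phi_x\\&+\varepsilon\sum_Jn_J\sum_{x\in\Lambda_J^g}\beta A(x')\,q^{Q(x)}\phi_x.\end{aligned}\tag{19}$$

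We now substitute the three terms of (3) into (17) and compare with (19). For a cusp $I$ or $J$ of $X_{x'}$ we have $L'\cap I=L\cap I$ and $L'\cap J=L\cap J$, and the number $n_J$ is unchanged. So the normalizations agree.

*First term.* It gives $\beta Z$, by the definition of the $Z_T$.

*Second term.* If $x'$ is dependent, this term is killed by $\omega$, and also $p_\sigma(x')=0$. Otherwise fix $I$ and the class of $x'$ in $\Lambda_I^d$. The $N_I$-orbits of its lifts to $(L^\vee)^d$ correspond to the components of the locus $\{\mathbf e((\varpi,x_i))=1,\ i\le d\}$. So the divisors $V(c)$ of the corresponding $\bar X_{x'}$ add up to the divisor $D_c$ of Lemma 2. Apply that lemma, and average over $a$ with the Gaussian measure. Since the kernel is homogeneous of degree one, we obtain the second term of (19).

*Third term.* Fix $J$ and the class of $x'$ in $\Lambda_J^d$. Each lift with positive definite span defines a connected locus $(\varpi,x')=0$ in the universal cover of $\Delta_J^\circ$. Distinct lifts give disjoint loci, and all other lifts give empty ones. So the $\Gamma_J$-orbits of these lifts correspond to the components of $\bigcap\zeta_{x_i}^{-1}(0)$. The boundary divisor of $\bar X_{x'}$ at $J$ maps birationally onto the closure of the corresponding component. After multiplication by $(-\omega)^{d-r(x')}$, their sum is $A(x')$. This gives the third term of (19).

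Hence $\beta\widehat Z-F_2=F_1$. ∎

## 8. Convergence and the end of the proof

The functional $\beta$ is arbitrary, so there is no a priori bound on $\beta Z_T$. We obtain one by adapting Pollack's argument [Po].

**Lemma 11.** *Let $h=h^++h^-$ transform under $\mathrm{Mp}_2(\mathbb Z)$ with weight $k>0$ and a unitary representation. Suppose that $h^+=\sum_{m\in N^{-1}\mathbb Z_{\ge0}}a_mq^m$ is holomorphic and that $\|h^-(\tau)\|\le E(1+v^{-1})^{C_1}$. Then*
$$\|a_m\|\ll(1+m)^{k+C_1}\Big(E+\sum_{m'\le\log N+C}\|a_{m'}\|\Big).$$
*The constant $C$ and the implied constant depend only on $k$ and $C_1$.*

*Proof.* Put $\mathsf M=\sup_{v\ge\sqrt3/2}\|h\|$, which is finite. Modularity gives $\|h(\tau)\|\le v^{-k}\mathsf M$ for $v\le1$. Taking Fourier coefficients at $v=\frac12$ gives $\|a_m\|\ll(\mathsf M+E)e^{\pi m}$. Hence, for any $R>0$,
$$\mathsf M\le O(E)+\sum_{m\le R}\|a_m\|+O\big((\mathsf M+E)\,Ne^{-\pi(\sqrt3-1)R}\big).$$
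For $R=\log N+C$ with $C$ large, the last term is at most $(\mathsf M+E)/2$. This bounds $\mathsf M$. Now take Fourier coefficients at $v=1/(1+m)$. ∎

**Proposition 12.** *The norms $\|\beta Z_T\|$ are bounded by a polynomial in $\operatorname{tr}T$.*

*Proof.* We prove by induction on $g$, for all $\beta$, that $\|\beta Z_T\|\ll(1+\det T)^C$ for $T>0$.

Singular matrices are covered by the induction hypothesis. Indeed, a singular $T\ge0$ of rank $r$ is $\mathrm{GL}_g(\mathbb Z)$-equivalent to $\operatorname{diag}(T_0,0)$, with $\det T_0\le(1+\operatorname{tr}T)^g$. The nonzero components of $Z_T$ are then those of $(-\omega)^{g-r}\cap Z_{T_0}$.

Fix $T'>0$ of size $d$ and a class in $(L^\vee/L)^d$. For $g=1$, take $T'$ empty. Let $N_0$ be the exponent of $L^\vee/L$, and let $U_0$ be the even lattice $N_0\mathbb Z^d$ with quadratic form $T'$.

Each $x'$ in the given class with $Q(x')=T'$ embeds $U_0\oplus L'$ in $L$ with finite index. The intertwining map turns $\widehat Z_{x'}$ into a modular form of weight $1+\frac{n-d}2$ for $\bar\rho_{U_0}\otimes\rho_L$. This unitary representation does not depend on $x'$. Let $h$ be the sum of these forms over the $\Gamma$-orbits of $x'$.

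The coefficients of the holomorphic part $h^+$ at $q^m$ are the components, in the given class, of $\beta Z_T$ for
$$T=\begin{pmatrix}T'&T'a\\a^tT'&a^tT'a+m\end{pmatrix},\qquad a\in U_0^\vee/U_0 .$$
We have $\det T=m\det T'$. The dimension of the representation and the common denominator of the exponents $m$ are $O(\det T')$.

We claim that the nonholomorphic part satisfies
$$\|h^-(\tau_g)\|\ll\big((1+\operatorname{tr}T')(1+v_g^{-1})\big)^C.\tag{20}$$
It is given by the last two terms of (19), or by (3) if $g=1$.

In the polytope term, Lemma 8 leaves polynomially many $x'$. Each contributes a sum over vectors $x_g^\perp$ with denominators $O(\det T')$. Its terms are
$$O\big(|c|\,v_g^{-1/2}e^{-\pi v_g\|x_g^\perp\|_c^2}\big),\qquad c=c_\sigma(x').$$
By Lemma 8, this sum satisfies (20). In the other term there are again polynomially many $x'$, and $\beta A(x')$ is polynomially bounded by (6). This proves (20).

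Let $\mathsf B(\mathsf d)$ be the maximum of $\|\beta Z_T\|$ over $T>0$ with $\det T\le\mathsf d$. It is finite, by $\mathrm{GL}_g(\mathbb Z)$-invariance. We may take $T$ Minkowski reduced. Then $\operatorname{tr}T\ll\mathsf d$ and $\det T'\ll\mathsf d^{1-1/g}$.

Apply Lemma 11 to $h$. The coefficients with $m'=0$ belong to singular matrices, which we may take of polynomial size. The other coefficients in the bound have determinant $O(\mathsf d^{1-1/g}\log\mathsf d)$. So, for large $\mathsf d$,
$$1+\mathsf B(\mathsf d)\le\mathsf d^{\,C}\big(1+\mathsf B(\mathsf d^{1-1/(2g)})\big).$$
Iterating gives $\mathsf B(\mathsf d)\ll\mathsf d^{\,2gC}$. ∎

**Proof of Theorems A and B.** For $g=1$, Proposition 3 shows that every $\beta\widehat Z$ is modular. Let $g\ge2$. By Proposition 12 and Lemma 6, $\beta\widehat Z$ converges absolutely and locally uniformly. By Proposition 10, so does $F_1$. It is a sum of Jacobi invariant terms, so $\beta\widehat Z$ is Jacobi invariant.

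The transformation law under the Siegel parabolic subgroup holds term by term. These two subgroups generate $\mathrm{Mp}_{2g}(\mathbb Z)$. Hence $\beta\widehat Z$ is modular for every $\beta$.

Let $B\subset\mathrm{CH}^g_{\mathbb Q}$ be the span of the classes $[V(\sigma)]$ and $A(x)$. It is finite-dimensional by Proposition 1, and $\Theta$ has coefficients in $B_{\mathbb C}$. If $\beta$ vanishes on $B$, then $\beta Z=\beta\widehat Z$ is a holomorphic Siegel modular form.

The space of such forms is finite-dimensional, so a fixed finite set of Fourier coefficients determines each of them. Therefore the components of the $Z_T$ span a finite-dimensional space modulo $B$, and hence a finite-dimensional space. The decay of the integrals follows from §6.2 for the polytope terms, and from the explicit formulas in §4 and §7 for the others. This proves Theorem A.

Finally, choose a $\mathbb Q$-linear section $\varsigma$ of $\mathrm{CH}^g_{\mathbb Q}\to\mathrm{CH}^g_{\mathbb Q}/B$, and put $b_T=\varsigma(Z_T\bmod B)-Z_T$. Then $\sum(Z_T+b_T)q^T$ is the image under $\varsigma$ of a holomorphic modular form. This proves Theorem B. ∎
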